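\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\bx}{\mathbf x}
\newcommand{\sas}{\mathrm S\alpha\mathrm S}
\newcommand{\Lb}[1]{\|#1\|_{L^\beta}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Boundedness and continuity of stable random fields]
{A Characterization of Boundedness and Continuity for Stable Random Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions on the kernel of an arbitrary
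symmetric $\alpha$-stable random field, $0<\alpha<2$, for its paths to be
bounded, to be continuous, or to have a prescribed uniform modulus of
continuity. They follow from a stable counterpart of the majorizing measure
theorem: the moments of the supremum are comparable to a deterministic chaining
functional, in which the approximations may depend on previously visited points
of the control measure space. We also introduce iterated envelopes of the
kernel and prove Sudakov and Dudley bounds in terms of them. In particular, we
find the order of the maximal moments of every stationary symmetric stable
field, with no assumption on the underlying group action.
\end{abstract}

\maketitle

\section{Introduction}

A real random field $\{X(t):t\in T\}$ is \emph{symmetric $\alpha$-stable}
($\sas$) when all linear combinations of finitely many of its values have
symmetric $\alpha$-stable laws. We take $0<\alpha<2$. We also take $T$ to be
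countable, which is no restriction for separable fields. Then, in law,
\begin{equation}\label{eq:rep}
X(t)=\int_S f_t(x)\,M(dx),\qquad t\in T,
\end{equation}
where $M$ is an $\sas$ random measure with a $\sigma$-finite control measure
$\mu$ on a standard Borel space $S$; see \cite{ST}. We call the family
$\cF=(f_t)_{t\in T}\subset L^\alpha(\mu)$ the \emph{kernel}. How can one tell
from the kernel whether the paths are bounded or continuous, and how large is
their supremum?

For Gaussian fields these questions are answered by the majorizing measure
theorem \cite{T87}. For $\alpha<1$ they are answered by the envelope
$\sup_t|f_t|$. For $1\le\alpha<2$ they have been a central problem of the
theory since the work of Marcus and Pisier \cite{MP}; see
\cite[Chapters 10 and 12]{ST} and \cite[Chapter 12]{LT}. A quantitative
instance is the problem of Xiao \cite{X}, who asked for sharp bounds on the
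maximal moments of stationary stable sequences in order to obtain moduli of
continuity. Panigrahi, Roy and Xiao \cite{PRX} found such bounds when the norm
of the envelope grows at least polynomially.

In this paper we answer these questions for all $\sas$ fields. We show that the
oscillation of $X$ has the order of
\[
\Gamma_\alpha(\cF)=\inf\ \sup_{t\in T}\ \sup_{x_1,x_2,\ldots\in S}\
\sum_{k\ge1}k^{-1/\alpha}\,\frac{|f_t(x_k)-g_k(x_k)|}{F_k(x_k)} .
\]
The infimum is over all ways of choosing an approximation $g_k$ and a tolerance
$F_k\ge0$, with $\int F_k^\alpha d\mu\le1$, from the earlier points $x_i$ and
the signs of the earlier errors $f_t(x_i)-g_i(x_i)$. There is no randomness in
this quantity, and $\mu$ enters only through the constraint on $F_k$. The field
is continuous exactly when its kernel is continuous in $t$ and the series can
be made to converge uniformly.

Section~\ref{sec:prelim} contains background and a discussion of earlier work.
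The results on maximal moments are stated in Section~\ref{sec:max}, and their
proofs are postponed to Section~\ref{sec:proofs}. Section~\ref{sec:cont} treats
continuity, and Section~\ref{sec:ex} gives three examples. A chaining lemma for
Bernoulli sums is proved in the appendix.

Throughout, $\beta\in(0,\alpha)$ is fixed. The letter $K$ denotes a finite
constant that may change from line to line and, unless we say otherwise,
depends only on $\alpha$ and $\beta$. We write $\|\cdot\|_\alpha$ for the
(quasi)norm of $L^\alpha(\mu)$, and $\Lb Z=(\E|Z|^\beta)^{1/\beta}$. For
$y\in\R^T$ let $\osc y=\sup_{s,t}|y(s)-y(t)|$, and put
$W=\sup_{s,t}|f_s-f_t|$. We use $0/0=0$ and $c/0=\infty$ for $c>0$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The series representation}
Let $\Pi$ be a Poisson process on $S\times(0,\infty)$ with intensity
$\nu=\mu\otimes\mathrm{Leb}$, and attach independent fair signs $\varepsilon_z$
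to its points. For $z=(x,v)$ and measurable $Q\ge0$, set
\[
a_t(z)=v^{-1/\alpha}f_t(x),\qquad
\xi(t)=\sum_{z\in\Pi}\varepsilon_za_t(z),\qquad
\xi^Q(t)=\sum_{z\in\Pi,\ v>Q(x)}\varepsilon_za_t(z).
\]
Then $X$ has the law of $C_\alpha^{1/\alpha}\xi$ for a constant $C_\alpha>0$
\cite[Section 3.10]{ST}, so we may work with $\xi$.

We use two classical inequalities \cite[Chapters 2 and 6]{LT}. Let $\|\cdot\|$
be a seminorm. If $Z,Z'$ are independent and $Z'$ is symmetric, then
\begin{equation}\label{eq:sym}
\P(\|Z\|>u)\le2\,\P(\|Z+Z'\|>u).
\end{equation}
If $Z$ is a finite-dimensional symmetric infinitely divisible vector whose
jumps have seminorm at most $\lambda$, then
\begin{equation}\label{eq:HJ}
\P(\|Z\|>2u+\lambda)\le4\,\P(\|Z\|>u)^2 .
\end{equation}
This is the Hoffmann-J{\o}rgensen inequality. It follows by stopping the
associated L\'evy process when its seminorm first exceeds $u$.

\begin{lemma}\label{lem:basic}
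Suppose that $\lambda>0$ and $\P(\osc\xi>\lambda)\le1/20$. Then
$\|W\|_\alpha\le\lambda$ and $\Lb{\osc\xi}\le K\lambda$. Moreover,
$\E(\osc\xi^Q)^2\le K\lambda^2$ whenever $Q\ge(W/\lambda)^\alpha$.
\end{lemma}

\begin{proof}
The probability that some $z\in\Pi$ has $v^{-1/\alpha}W(x)>\lambda$ is
$1-\exp(-\|W\|_\alpha^\alpha/\lambda^\alpha)$. By \eqref{eq:sym}, applied given
$\Pi$, it is at most $1/10$. Hence $\|W\|_\alpha\le\lambda$.

Restrict $\xi^Q$ to a finite subset of $T$ and let $q(u)=4\P(\osc\xi^Q>u)$. By
\eqref{eq:sym} and \eqref{eq:HJ}, $q(\lambda)\le2/5$ and $q(3u)\le q(u)^2$ for
$u\ge\lambda$. So $q(3^n\lambda)\le(2/5)^{2^n}$, and the last assertion follows
by monotone convergence.

Finally, take $Q=(W/\lambda)^\alpha$. Then
$\osc(\xi-\xi^Q)\le\lambda\sum_iu_i^{-1/\alpha}$, where the $u_i$ form a Poisson
process on $(0,1]$ of rate $\int Q\,d\mu\le1$. The $\beta$-th moment of this sum
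over $i$ is at most $K$.
\end{proof}

Subtracting one function $f_{t_0}$ from the whole kernel does not change the
increments. In the situation of the lemma we may therefore assume $f_{t_0}=0$
and, after discarding a null set, $W<\infty$. Let $Q_*$ be the sum of
$(W/\lambda)^\alpha$ and a strictly positive function of integral at most $1$.
Then
\begin{equation}\label{eq:Qstar}
\int Q_*\,d\mu\le2,\qquad \sup_t|f_t|\le\lambda Q_*^{1/\alpha},\qquad
\E\sup_t|\xi^Q(t)|^2\le K\lambda^2\quad\text{for }Q\ge Q_* .
\end{equation}

\subsection{Related works on suprema of stable processes}
Two necessary conditions for boundedness are classical. The first is
$W\in L^\alpha(\mu)$, which is also sufficient if $\alpha<1$
\cite[Chapter 10]{ST}. The second concerns the metric $\|f_s-f_t\|_\alpha$. It
was found in entropy form by Marcus and Pisier \cite{MP}, who proved it
sufficient for stationary harmonizable fields with $\alpha>1$, and in
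majorizing measure form by Talagrand \cite{T88}. In general the two conditions
together do not control the supremum. Sufficient conditions based on
bracketing, such as those of Andersen, Gin\'e and Zinn \cite{AGZ}, are not sharp
either. Section~\ref{sec:ex} illustrates both facts.

The strongest general results are decomposition theorems. Talagrand \cite{T93},
and Bednorz and Martynek \cite{BM} in full generality, showed that a bounded
symmetric infinitely divisible process splits into two parts. One is controlled
by metric chaining. The other is dominated by a bounded positive process of the
form $\sum_{z\in\Pi}|a_t(z)|$. This leaves the problem of deciding when such a
positive process is bounded; see \cite[Chapter 13]{T21}. Following the theorem
of Park and Pham \cite{PP} on selector processes, Bednorz, Martynek and Meller
\cite{BMM} proved that the event that its supremum is large can be covered by
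simple events of small total probability. Their theorem provides witnesses for
this event, rather than a chaining functional for the supremum.

For a stationary field on $\Z^d$, write
\begin{equation}\label{eq:Mn}
M_n=\max_{t\in\{0,\dots,n-1\}^d}|X(t)|,\qquad
b_n=\Big\|\max_{t\in\{0,\dots,n-1\}^d}|f_t|\Big\|_\alpha .
\end{equation}
Samorodnitsky \cite{S04} related $M_n$ to $b_n$, and $b_n$ to the ergodic
properties of the underlying nonsingular action. The moment estimates of
\cite{PRX} build on his work. They show that $\Lb{M_n}=O(b_n)$ when $b_n$ is
bounded below by a positive power of $n$.

\subsection{Our contributions}
Theorem~\ref{thm:main} characterizes boundedness, with two-sided bounds, and
Theorem~\ref{thm:cont} characterizes continuity. The value $\alpha=1$ is
included. Like Talagrand's $\gamma_2$, the functional $\Gamma_\alpha$ is an
infimum and need not be easy to evaluate. Theorem~\ref{thm:env} therefore gives
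bounds in terms of an explicit sequence of numbers. These differ from each
other only as the Gaussian bounds of Sudakov and Dudley do. The proofs use
neither the majorizing measure theorem nor the results of \cite{BM,PP}.

Several ideas come from other fields. Predicting by means of the expected
supremum of the remaining noise is a method of online learning \cite{RSS}. Our
new step is to remove from the Poisson noise, in each round, the unit of
intensity that matters most. Indexing approximations by a few points of the
sample is the idea behind sample compression \cite{FW} and hypergraph
containers \cite{BMS,SaT}. We count these approximations by a change of measure,
in the spirit of \cite{AB}; see \cite{LZ} for a different use of Bayesian ideas
in chaining. The iterated envelopes are a measure-dependent version of
Littlestone's dimension \cite{L} and its real-valued analogue \cite{RST}, and
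Proposition~\ref{prop:env} adapts Littlestone's optimal algorithm.

\section{Maximal Moments of $\sas$ Random Fields}\label{sec:max}

\subsection{The chaining functional}

\begin{defn}\label{def:scheme}
A \emph{word} is a finite sequence $w=((x_1,s_1),\dots,(x_n,s_n))$ in
$S\times\{-1,1\}$, of length $|w|=n\ge0$. A \emph{scheme} assigns to each word
two functions $g_w:S\to\R$ and $F_w:S\to[0,\infty)$, jointly measurable in
$(w,x)$, with $\|F_w\|_\alpha\le1$.

Let $t\in T$ and $\bx=(x_1,x_2,\dots)\in S^{\mathbb N}$. Starting from the empty
word $w_0$, obtain $w_k$ by appending $(x_k,s_k)$ to $w_{k-1}$, where $s_k=1$ if
$f_t(x_k)>g_{w_{k-1}}(x_k)$ and $s_k=-1$ otherwise. Put
\begin{equation}\label{eq:rk}
r_k(t,\bx)=k^{-1/\alpha}\,
\frac{|f_t(x_k)-g_{w_{k-1}}(x_k)|}{F_{w_{k-1}}(x_k)} .
\end{equation}
The \emph{cost} of the scheme is $\sup_{t,\bx}\sum_{k\ge1}r_k(t,\bx)$, and
$\Gamma_\alpha(\cF)$ is the infimum of the costs of all schemes. A $\mu$-null
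set may be discarded from $S$ before the scheme is chosen.
\end{defn}

The following is our main result.

\begin{thm}\label{thm:main}
For every $\sas$ random field \eqref{eq:rep} with $0<\alpha<2$,
\[
K^{-1}\,\Gamma_\alpha(\cF)\le
\Big(\E\sup_{s,t\in T}|X(s)-X(t)|^\beta\Big)^{1/\beta}
\le K\,\Gamma_\alpha(\cF).
\]
The paths of $X$ are almost surely bounded if and only if
$\Gamma_\alpha(\cF)<\infty$.
\end{thm}

\begin{remark}
In classical chaining, the approximation available at step $k$ is determined by
about $k$ bits of information on $t$. Here it is determined by $k-1$ bits and by
the points $x_1,\dots,x_{k-1}$, and nothing is paid for describing these
points. Example~\ref{ex:plane} shows why this matters.
\end{remark}

\subsection{Iterated envelopes}

\begin{defn}
For $\theta>0$ we define families $\cV_k(\theta)$ of finite subsets of $T$.
Let $\cV_0(\theta)$ consist of all nonempty finite sets. Given $\cV_k(\theta)$
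and a finite set $V\subset T$, put
\[
U_{V,k}(x)=\max_{V'}\min_{t\in V'}f_t(x),\qquad
L_{V,k}(x)=\min_{V'}\max_{t\in V'}f_t(x).
\]
Here $V'$ runs over the members of $\cV_k(\theta)$ contained in $V$, with
$\max\emptyset=-\infty$ and $\min\emptyset=\infty$. Let $\cV_{k+1}(\theta)$
consist of those $V$ for which $\|(U_{V,k}-L_{V,k})_+\|_\alpha>\theta$. The
\emph{$k$-th envelope number} of $\cF$ is
\[
b^{(k)}=b^{(k)}(\cF)=\sup\{\theta>0:\cV_k(\theta)\ne\emptyset\},\qquad k\ge1,
\]
where the supremum of the empty set is $0$.
\end{defn}

Each $\cV_k(\theta)$ is closed under taking finite supersets. A member of
$\cV_{k+1}(\theta)$ contains a member of $\cV_k(\theta)$, so
$\cV_{k+1}(\theta)\subset\cV_k(\theta)$. Thus
$\|W\|_\alpha=b^{(1)}\ge b^{(2)}\ge\cdots$. For $u>0$ let
\[
H(u)=\sum_{k=1}^{\lceil u\rceil}k^{-1/\alpha}.
\]
For large $u$ this has the order $1$, $\log u$ or $u^{1-1/\alpha}$ according as
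$\alpha<1$, $\alpha=1$ or $\alpha>1$.

\begin{thm}\label{thm:env}
For every $\sas$ random field \eqref{eq:rep},
\[
K^{-1}\sup_{k\ge1}H(k)\,b^{(k)}\le\Lb{\osc X}\le
K\sum_{k\ge1}k^{-1/\alpha}\,b^{(k)} .
\]
\end{thm}

For stationary fields we obtain the following answer to Xiao's problem.

\begin{cor}\label{cor:stat}
Let $X$ be a nonzero stationary $\sas$ field on $\Z^d$, with $M_n$ and $b_n$ as
in \eqref{eq:Mn}. Let $\cF_n$ consist of $0$ and the $f_t$ with
$t\in\{0,\dots,n-1\}^d$. Put $N=n^d+1$ and $B_n=\max_kH(k)b^{(k)}(\cF_n)$. Then,
for all $n\ge1$,
\begin{gather}
K^{-1}\Gamma_\alpha(\cF_n)\le\Lb{M_n}\le K\Gamma_\alpha(\cF_n),\label{eq:s1}\\
K^{-1}B_n\le\Lb{M_n}\le KB_n(1+\log\log_2N),\label{eq:s2}\\
K^{-1}b_n\le\Lb{M_n}\le Kb_n\,H\Big(\frac{\log N}{\log(2b_n/b_1)}\Big).
\label{eq:s3}
\end{gather}
\end{cor}

If $b_n$ grows at least polynomially, the argument of $H$ in \eqref{eq:s3} is
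bounded, and we recover the estimate of \cite{PRX} quoted above.

\subsection{Three propositions}
The theorems rest on three statements, which we also need in
Section~\ref{sec:cont}. For the upper bounds it helps to allow more general
information than signs.

\begin{defn}
Let $L\ge2$. An \emph{$L$-labelled scheme} is defined as in
Definition~\ref{def:scheme}, with two changes. The symbols $s_i$ in a word are
positive integers. For each $t$, the symbol $s_k$ is given by some prescribed
function of $(w_{k-1},x_k)$, subject to $s_1s_2\cdots s_k\le L^k$ for all $k$
and $\bx$. The terms \eqref{eq:rk} and the cost are as before.
\end{defn}

Every scheme may be regarded as a $2$-labelled scheme.

\begin{propn}\label{prop:up}
If $\cF$ has an $L$-labelled scheme of cost at most $A$, then
$\Lb{\osc X}\le KA$, where $K$ depends only on $\alpha$, $\beta$ and $L$.
\end{propn}

\begin{propn}\label{prop:low}
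Let $\lambda>0$ and let $Q_0:S\to(0,\infty)$ be integrable. Suppose that
$\sup_t|f_t|\le\lambda Q_0^{1/\alpha}$ and
$\E\sup_t|\xi^{Q_0}(t)|\le\lambda$. Then there are jointly measurable functions
$g_w:S\to\R$ and $Q_w:S\to(0,\infty)$ such that
$\int Q_w\,d\mu\le\int Q_0\,d\mu+|w|+1$ and
\[
\sum_{k=1}^n s_k\,\frac{f_t(x_k)-g_{w_{k-1}}(x_k)}{Q_{w_{k-1}}(x_k)^{1/\alpha}}
\le2e^2\lambda
\]
for every $t\in T$ and every word $((x_1,s_1),\dots,(x_n,s_n))$ in
$S\times\{-1,1\}$. Here $w_k$ is its initial segment of length $k$.
\end{propn}

\begin{propn}\label{prop:env}
Let $T$ be finite and let $\theta_j>b^{(2^j)}$ for $j\ge0$. There is an
$11$-labelled scheme such that, for all integers $J\ge0$,
\[
\sup_{t,\bx}\sum_{k\ge2^J}r_k(t,\bx)\le
K\sum_{j\ge0}2^{j(1-1/\alpha)}\,\theta_j\,2^{-(J-j)_+/(2\alpha)} .
\]
\end{propn}

We shall use the last proposition together with the inequality
\begin{equation}\label{eq:dyadic}
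\sum_{j\ge0}2^{j(1-1/\alpha)}b^{(2^j)}\le2\sum_{k\ge1}k^{-1/\alpha}b^{(k)},
\end{equation}
which holds because $k^{-1/\alpha}b^{(k)}$ is nonincreasing.

\section{Continuity and Uniform Modulus of Continuity}\label{sec:cont}

In this section $\rho$ is a totally bounded metric on the countable set $T$. A
field on a compact metric space that is continuous in probability has a
continuous version exactly when its restriction to a countable dense set is
almost surely uniformly continuous. So the next theorem settles the question of
sample continuity.

\begin{thm}\label{thm:cont}
The paths of $X$ are almost surely uniformly continuous on $(T,\rho)$ if and
only if both of the following hold.
\begin{enumerate}
\item For $\mu$-almost every $x$, the function $t\mapsto f_t(x)$ is uniformly
continuous.
\item There is a scheme of finite cost for which
$R_n:=\sup_{t,\bx}\sum_{k>n}r_k(t,\bx)$ tends to $0$ as $n\to\infty$.
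\end{enumerate}
\end{thm}

\begin{proof}
Let $\cF_h$ be the kernel $(f_s-f_t)$ indexed by the pairs with
$\rho(s,t)\le h$. Let $W_h$ and $\Omega_h$ be the suprema of $|f_s-f_t|$ and of
$|X(s)-X(t)|$ over these pairs.

\emph{Sufficiency.} Take any $L$-labelled scheme of finite cost for $\cF$. Its
first step shows that $W\in L^\alpha(\mu)$. We build a labelled scheme for
$\cF_h$. For the pair $(s,t)$, run the given scheme for $s$ and for $t$ along
the same sequence $\bx$, producing words $w$ and $w'$. Encode the two symbols
$i,i'$ of each step by one integer, using a bijection
$\mathbb N^2\to\mathbb N$ whose value is at most $\max(i,i')^2$. The symbol
constraint then holds with $L^4$.

In the first $n$ steps use $g=0$ and $F=W_h/\|W_h\|_\alpha$. (The case
$\|W_h\|_\alpha=0$ is trivial.) Afterwards use $g=g_w-g_{w'}$ and
$F^\alpha=(F_w^\alpha+F_{w'}^\alpha)/2$. The cost is at most
$n\|W_h\|_\alpha+2^{1+1/\alpha}R_n$, so Proposition~\ref{prop:up} gives
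\begin{equation}\label{eq:mod}
\Lb{\Omega_h}\le K\big(n\|W_h\|_\alpha+R_n\big),
\end{equation}
with $K$ depending also on $L$. By (1) and dominated convergence,
$\|W_h\|_\alpha\to0$ as $h\to0$. Letting $h\to0$ and then $n\to\infty$, we get
$\Lb{\Omega_h}\to0$. Since $\Omega_h$ is monotone in $h$, it tends to $0$ almost
surely.

\emph{Necessity.} Suppose that $\Omega_h\to0$ almost surely.
Lemma~\ref{lem:basic}, applied to $\cF_h$, gives $\|W_h\|_\alpha\to0$. As $W_h$
is monotone in $h$, (1) follows.

The paths are bounded, so we may assume \eqref{eq:Qstar} for some $\lambda$. As
$n\to\infty$, the variance of $\xi^{nQ_*}(t)$ tends to $0$ for each $t$. By
\eqref{eq:sym}, the modulus of continuity of $\xi^{nQ_*}$ at scale $h$ tends to
$0$ in probability as $h\to0$, uniformly in $n$. Using a finite $h$-net, we see
that $\sup_t|\xi^{nQ_*}(t)|\to0$ in probability. By \eqref{eq:Qstar} it also
converges in $L^1$.

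Hence for each $j\ge1$ there is $n_j$ such that Proposition~\ref{prop:low}
applies to $Q_0=n_jQ_*$ with $2^{-j}$ in place of $\lambda$. Put $n_0=1$, for
which it applies with $K\lambda$. Choose integers $0=k_0<k_1<\cdots$ with
$k_j\ge2n_j$ for $j\ge1$. At a step $k\in(k_j,k_{j+1}]$, use the functions $g$
and $Q$ that the proposition for $n_jQ_*$ assigns to the part of the word
written after step $k_j$. Then $\int Q\,d\mu\le3k$, and we set
$F=(Q/3k)^{1/\alpha}$. The terms $r_k$ of the $j$-th block sum to at most
$K2^{-j}$ for $j\ge1$, and to at most $K\lambda$ for $j=0$. This proves (2).
\end{proof}

The first corollary is a stable analogue of Dudley's criterion.

\begin{cor}
If condition (1) holds and $\sum_kk^{-1/\alpha}b^{(k)}<\infty$, then the paths
of $X$ are almost surely uniformly continuous.
\end{cor}

\begin{proof}
On each finite subset of $T$, apply \eqref{eq:mod} to the scheme of
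Proposition~\ref{prop:env} with $\theta_j=b^{(2^j)}(\cF)+2^{-j}$. The resulting
bound on $R_n$ does not depend on the subset. It tends to $0$ by
\eqref{eq:dyadic} and dominated convergence. Conclude as above.
\end{proof}

The second identifies all uniform moduli of continuity.

\begin{cor}
Let $\varphi:(0,\infty)\to(0,\infty)$. Let $\cF_h^\varphi$ consist of $0$ and
the functions $(f_s-f_t)/\varphi(\rho(s,t))$ with $0<\rho(s,t)\le h$. Then
\[
\lim_{h\to0+}\ \sup_{0<\rho(s,t)\le h}\frac{|X(s)-X(t)|}{\varphi(\rho(s,t))}
\]
is almost surely finite if and only if $\Gamma_\alpha(\cF_h^\varphi)<\infty$ for
some $h>0$. It is almost surely zero if and only if
$\Gamma_\alpha(\cF_h^\varphi)\to0$ as $h\to0$.
\end{cor}

\begin{proof}
The supremum is half the oscillation of the field with kernel $\cF^\varphi_h$,
and it decreases as $h\downarrow0$. Both ``if'' statements follow from
Theorem~\ref{thm:main}. If the limit is almost surely finite, the hypothesis of
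Lemma~\ref{lem:basic} holds for $\cF_h^\varphi$ with some $\lambda$ and all
small $h$. If the limit is zero, $\lambda$ can be taken arbitrarily small. The
lemma and Theorem~\ref{thm:main} then give
$\Gamma_\alpha(\cF_h^\varphi)\le K\lambda$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Stable L\'evy motion}
Let $f_t=1_{[0,t]}$ for rational $t\in[0,1]$, and let $\mu$ be Lebesgue measure
on $[0,1]$. Then $(U_{V,k}-L_{V,k})_+$ is the indicator of the interval
$(\min_{V'}\max V',\ \max_{V'}\min V']$. So a set belongs to
$\cV_{k+1}(\theta)$ exactly when it contains two members of $\cV_k(\theta)$,
one lying more than $\theta^\alpha$ to the right of the other. By induction,
\[
b^{(k)}=(2^k-1)^{-1/\alpha}.
\]
The series in Theorem~\ref{thm:env} converges geometrically, although the
process is at the borderline where chaining with moments of increments fails.

\subsection{Superposed rotations}
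Let $\alpha\ge1$. Fix $r\ge2$ and, for large $q$, distinct primes
$q_1,\dots,q_r$ in $[q,2q]$. Let $S$ be the disjoint union of the groups
$\Z/q_i\Z$, each carrying the uniform measure of total mass $1/r$. For $t\in\Z$
let $f_t$ be the indicator of the $r$ points $t\bmod q_i$. This defines a
stationary sequence. For $n=q_1\cdots q_r$ we have $b_n=1$ and
$b_1\le q^{-1/\alpha}$.

Identify $\{0,\dots,n-1\}$ with $\prod_i\Z/q_i\Z$. Let $k\le r$ and
$\theta^\alpha<(r-k+1)/r$. We claim that a set obtained by fixing $j\le k$
coordinates belongs to $\cV_{k-j}(\theta)$. This is clear for $j=k$. If $j<k$
and $x$ lies in one of the $r-j$ free components, then by fixing one more
coordinate we can force either $f_t(x)=1$ or $f_t(x)=0$. The claim follows by
downward induction. Theorem~\ref{thm:env} with $k=\lceil r/2\rceil$ now gives
\[
\Lb{M_n}\ge K^{-1}H(r).
\]
Since $\log(n+1)/\log(2b_n/b_1)\le Kr$, the upper bound in \eqref{eq:s3} is
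attained. On the other hand, the envelope has norm $1$, and the metric
functional of \cite{T88} is at most $Kb_1H(\log_2 n)$, which tends to $0$ as
$q\to\infty$. Neither classical quantity detects the factor $H(r)$.

\subsection{Difference sets}\label{ex:plane}
Let $q$ be prime and $n=q^2+q+1$. By Singer's theorem there is a set
$D\subset\Z/n\Z$ of size $q+1$ whose distinct translates meet in exactly one
point. Let $\mu$ be the uniform probability on $\Z/n\Z$, and let $f_t=1_{D+t}$
for $0\le t<n$.

A member of $\cV_3(\theta)$ would contain some $V\in\cV_2(\theta)$ whose
translates all pass through one point $x$. There would then be a point that
lies on two translates in $V$ and is missed by another. This is impossible,
since two of them meet only at $x$. Hence $b^{(3)}=0$, and
Theorem~\ref{thm:env} gives $\Lb{\osc X}\le K$ for every $q$.

By contrast, any partition of the index set into at most $q$ cells has a cell
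with at least $q+1$ translates. These cover at least $(q+1)(q+2)/2$ points and
share at most one. On that cell $\|\sup_{s,t}|f_s-f_t|\|_\alpha^\alpha\ge1/2$.
So the bracketing numbers at a fixed scale tend to infinity with $q$. The
advantage of a scheme is that two points of $D+t$ identify $t$, while a
partition needs about $2\log_2q$ bits to do so.

\section{Proofs from Section~\ref{sec:max}}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:low}}
For integrable $Q\ge Q_0$ and $y,u\in\ell^\infty(T)$, put
\[
\Phi_Q(y)=\E\sup_t\big(y(t)+\xi^Q(t)\big),\qquad
D_Q(y;u)=\frac{\Phi_Q(y+u)+\Phi_Q(y-u)}2-\Phi_Q(y).
\]
By Jensen's inequality, $\E\sup_t|\xi^Q(t)|\le\lambda$ and
$\Phi_Q(y)\ge\sup_ty(t)$. The function $\Phi_Q$ is convex and $1$-Lipschitz,
and it commutes with the addition of constants. Hence
\begin{equation}\label{eq:D}
0\le D_Q(y;u)\le\|u\|_\infty,\qquad
D_Q(y;cu)\le c\,D_Q(y;u)\quad(0\le c\le1).
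\end{equation}
Write $a(z)=(a_t(z))_{t\in T}$. Note that $\|a(z)\|_\infty\le\lambda$ when
$v\ge Q_0(x)$.

Let $Q'\ge Q$ with $\int(Q'-Q)\,d\mu\le\delta$. Then
$\Phi_Q(y)=\E\Phi_{Q'}(y+\zeta)$, where $\zeta=\xi^Q-\xi^{Q'}$ is the sum over
the points of $\Pi$ in $\{Q(x)<v\le Q'(x)\}$. There is no such point with
probability at least $e^{-\delta}$. Since $D_Q(y;u)=\E D_{Q'}(y+\zeta;u)$, we get
\begin{equation}\label{eq:compare}
e^{-\delta}D_{Q'}(y;u)\le D_Q(y;u)\le D_{Q'}(y;u)+\delta\|u\|_\infty .
\end{equation}
By the symmetry of $\zeta$, and keeping only the event that there is exactly
one such point,
\begin{equation}\label{eq:gain}
\Phi_Q(y)-\Phi_{Q'}(y)=\E D_{Q'}(y;\zeta)\ge
e^{-\delta}\int_{\{Q<v\le Q'\}}D_{Q'}(y;a(z))\,\nu(dz).
\end{equation}

The next lemma is the key step. It says that removing one well-chosen unit of
intensity pays for a fixed multiple of any single jump that remains.

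\begin{lemma}\label{lem:step}
Let $y\in\ell^\infty(T)$, let $Q\ge Q_0$ be finite and integrable, and let
$1/\delta$ be a positive integer. There is a finite function $Q'\ge Q$ with
$\int(Q'-Q)\,d\mu\le1$ such that, for all $z=(x,v)$ with $v\ge Q'(x)$,
\[
\frac{\Phi_{Q'}(y+e^{-2}a(z))+\Phi_{Q'}(y-e^{-2}a(z))}2\le\Phi_Q(y)+\delta\lambda .
\]
\end{lemma}

\begin{proof}
For $v\ge Q(x)$ let $\psi(x,v)=D_Q(y;a(x,v))$. By \eqref{eq:D}, $\psi$ is
continuous and nonincreasing in $v$, and strictly decreasing while it is
positive. Also $\psi(x,v)\le\lambda(Q_0(x)/v)^{1/\alpha}$. Therefore
\[
G(\eta)=\nu\{(x,v):v>Q(x),\ \psi(x,v)>\eta\}
\]
is finite and continuous for $\eta>0$, and $G(\lambda)=0$. Let $\eta$ be the
smallest number in $[\delta\lambda,\lambda]$ with $G(\eta)\le\delta$, and put
\[
Q^+(x)=\min\{v\ge Q(x):\psi(x,v)\le\eta\}.
\]
Then $\int(Q^+-Q)\,d\mu=G(\eta)\le\delta$. We claim that
\begin{equation}\label{eq:substep}
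\Phi_Q(y)-\Phi_{Q^+}(y)\ge e^{-1}\delta(\eta-\delta\lambda).
\end{equation}
If $\eta=\delta\lambda$, this only says that the left side is nonnegative.
Otherwise $G(\eta)=\delta$. By \eqref{eq:compare},
$D_{Q^+}(y;a(z))\ge\eta-\delta\lambda$ on $\{Q<v<Q^+\}$, so \eqref{eq:gain}
gives the claim.

Perform the operation $Q\mapsto Q^+$ a total of $1/\delta$ times, keeping $y$
fixed. This gives $Q=Q^{(0)}\le Q^{(1)}\le\dots\le Q^{(1/\delta)}=:Q'$ and
thresholds $\eta_1,\dots,\eta_{1/\delta}$. If $v\ge Q'(x)$, then for every $i$
the left inequality in \eqref{eq:compare}, with $1$ in place of $\delta$, gives
\[
D_{Q'}(y;a(z))\le e\,D_{Q^{(i-1)}}(y;a(z))\le e\,\eta_i .
\]
Averaging over $i$ and summing \eqref{eq:substep}, we obtain
\[
D_{Q'}(y;a(z))\le e^2\big(\Phi_Q(y)-\Phi_{Q'}(y)\big)+e\delta\lambda .
\]
Now apply \eqref{eq:D} with $c=e^{-2}$.
\end{proof}

We define pairs $(y_k,Q_k)$ along any word, starting from $(0,Q_0)$. Suppose
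that $(y_{k-1},Q_{k-1})$ is determined by $w_{k-1}$. Let $Q_k=Q_{w_{k-1}}$ be
the function $Q'$ that Lemma~\ref{lem:step} gives for this pair and
$\delta=2^{-k}$. Put $c(x)=e^{-2}Q_k(x)^{-1/\alpha}$ and $f(x)=(f_t(x))_t$, and
define
\begin{align*}
g_{w_{k-1}}(x)&=\frac{\Phi_{Q_k}\big(y_{k-1}+c(x)f(x)\big)
-\Phi_{Q_k}\big(y_{k-1}-c(x)f(x)\big)}{2c(x)},\\
y_k(t)&=y_{k-1}(t)+s_k\,c(x_k)\big(f_t(x_k)-g_{w_{k-1}}(x_k)\big).
\end{align*}
These functions are jointly measurable in $(w_{k-1},x)$. Indeed, they are built
by integration, suprema over the countable set $T$, and minima that can be
computed as infima over rationals.

For either value of $s_k$, the choice of $g_{w_{k-1}}$ makes $\Phi_{Q_k}(y_k)$
equal to the average of $\Phi_{Q_k}(y_{k-1}\pm c(x_k)f(x_k))$. The lemma with
$z=(x_k,Q_k(x_k))$ gives
$\Phi_{Q_k}(y_k)\le\Phi_{Q_{k-1}}(y_{k-1})+2^{-k}\lambda$. Hence
\[
y_n(t)\le\Phi_{Q_n}(y_n)\le\Phi_{Q_0}(0)+\lambda\le2\lambda .
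\]
The sum in the proposition is $e^2y_n(t)$. \qed

\subsection{Proof of Proposition~\ref{prop:up}}
By monotone convergence we may take $T$ finite. We may also assume that
$0<A<\infty$ and $f_{t_0}=0$, after subtracting $f_{t_0}$ from every $f_t$ and
every $g_w$. The idea is to run the scheme on points of $\Pi$ itself, and to
show that this gives a majorizing measure for the vectors
$a_t\in\ell^2(\Pi)$. For $a,b\in\R^\Pi$ and $\delta>0$ let
\[
\varrho_\delta(a,b)^2=\sum_{z\in\Pi}\min\big(|a(z)-b(z)|^2/\delta^2,\,1\big).
\]

\smallskip\noindent\emph{Step 1: a measure on routes.}
A \emph{route} of length $n\ge0$ is a sequence
$\omega=((z_1,s_1),\dots,(z_n,s_n))$ with distinct $z_i=(x_i,v_i)\in\Pi$ and
positive integers $s_i$. Forgetting the $v_i$ gives a word $w$. Let $\omega|i$
be the initial segment of length $i$, and let
$\Pi_\omega=\Pi\setminus\{z_1,\dots,z_n\}$. Put
\begin{gather*}
Q_\omega=(n+1)F_w^\alpha,\qquad
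b_\omega(z)=v^{-1/\alpha}g_w(x),\qquad
p_\omega(z)=\min\big(1,Q_\omega(x)/v\big)^{2/\alpha},\\
N_\omega=\sum_{z\in\Pi_\omega}p_\omega(z),\qquad
\pi(\omega)=\prod_{i=1}^n\frac{p_{\omega|i-1}(z_i)}{i}.
\end{gather*}
Since $\alpha<2$, we have
$\int p_\omega\,d\nu=\kappa\int Q_\omega\,d\mu\le\kappa(n+1)$, where
$\kappa=2/(2-\alpha)$.

The multivariate Mecke formula \cite[Chapter 4]{LP} states that, for $h\ge0$,
\[
\E\sum_{z_1,\dots,z_n\in\Pi\text{ distinct}}
h\big(z_1,\dots,z_n,\Pi\setminus\{z_1,\dots,z_n\}\big)
=\int\E\,h(z_1,\dots,z_n,\Pi)\,d\nu^n .
\]
Also $\E\exp\sum_{z\in\Pi}p(z)=\exp\int(e^p-1)\,d\nu\le\exp(2\int p\,d\nu)$ for
deterministic $0\le p\le1$. Integrating out $z_n,\dots,z_1$ in this order, and
using $\sum_s(2s^2)^{-1}\le1$, we get
\[
\E\sum_{|\omega|=n}\pi(\omega)\,e^{N_\omega}\prod_{i=1}^n\frac1{2s_i^2}
\le\kappa^ne^{2\kappa(n+1)}\le e^{3\kappa(n+1)} .
\]
So, with probability at least $0.99$, the weights
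\[
m(\omega)=\frac1{100}\,\pi(\omega)\,e^{N_\omega-(3\kappa+1)(|\omega|+1)}
\prod_i\frac1{2s_i^2}
\]
have total mass at most $1$. In that case $N_\omega<\infty$ whenever
$\pi(\omega)>0$.

The first step of the scheme gives $|f_t-g_\emptyset|\le AF_\emptyset$, so
$\|W\|_\alpha\le2A$. The sum $\sum_{z\in\Pi}v^{-2/\alpha}W(x)^2$ has the law of
$\|W\|_\alpha^2\sum_iu_i^{-2/\alpha}$, where the $u_i$ form a unit rate Poisson
process on $(0,\infty)$. Hence, with probability at least $0.99$,
\begin{equation}\label{eq:l2}
\|a_t\|_{\ell^2(\Pi)}\le KA\qquad\text{for all }t.
\end{equation}
Fix a realization of $\Pi$ with both properties.

\smallskip\noindent\emph{Step 2: a random route towards $t$.}
Fix $t\in T$. We define a random process $(\omega(\ell))_{\ell\ge0}$ on routes,
starting from the empty route. Write $\mathbf P$ and $\mathbf E$ for its law and
expectation. Its symbols are always those prescribed for $t$. Suppose it has
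arrived at a route $\omega$ of length $n$, with word $w$ and $\pi(\omega)>0$. Let
\[
r(z)=\frac{|f_t(x)-g_w(x)|}{Q_\omega(x)^{1/\alpha}},\qquad
\Psi(\delta)=\frac1{(n+1)\delta^2}
\sum_{z\in\Pi_\omega,\ r(z)>\delta}p_\omega(z)\,r(z)^2 .
\]
The number $r(z)$ is the term $r_{n+1}$ of \eqref{eq:rk} when $x_{n+1}=x$. Thus
$r\le A$, and $\Psi$ is finite and nonincreasing, with $\Psi(A)=0$.

If $p_\omega r$ vanishes on $\Pi_\omega$, put $\Delta(\omega)=0$ and stay at
$\omega$ forever. Otherwise $\Psi(0+)=\infty$, and we can choose
$\Delta=\Delta(\omega)>0$ with $\Psi(\Delta)>1\ge\Psi(2\Delta)$. Select a point
$z\in\Pi_\omega$ with $r(z)>\Delta$, with probability
\[
\frac{p_\omega(z)\,r(z)^2}{(n+1)\Delta^2\,\Psi(\Delta)} .
\]
Stay at $\omega$ for the time $\tau=1+2\log(r(z)/\Delta)$, and then append $z$
with its symbol.

We need three facts. First, $1\le\tau\le2r(z)/\Delta$. The values $r(z)$ of the
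selected points sum to at most $A$, so on every path
\begin{equation}\label{eq:int}
\int_0^\infty\Delta(\omega(\ell))\,d\ell\le2A .
\end{equation}
Second, $z$ is selected with probability at most $e^\tau p_\omega(z)/(n+1)$. The
arrival time at a route is determined by that route. So if
$\mathbf P(\omega(\ell)=\omega)>0$, then
\begin{equation}\label{eq:lik}
|\omega|\le\ell\qquad\text{and}\qquad
\mathbf P(\omega(\ell)=\omega)\le e^\ell\,\pi(\omega).
\end{equation}
Third, for every route $\omega$ that can be visited and every
$\delta>2\Delta(\omega)$,
\begin{equation}\label{eq:near}
\varrho_\delta(a_t,b_\omega)^2\le2|\omega|+1+N_\omega .
\end{equation}
To see this, note that $|a_t(z)-b_\omega(z)|^2=p_\omega(z)r(z)^2$ if
$v>Q_\omega(x)$, and that $p_\omega(z)=1$ otherwise. Thus a point of
$\Pi_\omega$ with $v\le Q_\omega(x)$ or $r(z)\le\delta$ contributes at most
$p_\omega(z)$. The other points of $\Pi_\omega$ contribute at most
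$(|\omega|+1)\Psi(\delta)\le|\omega|+1$ in total. The points of $\omega$
contribute at most $|\omega|$.

\smallskip\noindent\emph{Step 3: the mass of balls.}
For $j\ge1$ let $\bar\Delta_j$ be the average of $\mathbf E\Delta(\omega(\ell))$
over $\ell\in[2^{j-1},2^j]$. By \eqref{eq:int}, $\sum_j2^j\bar\Delta_j\le4A$.
Choose $\ell$ in this interval with
$\mathbf E\Delta(\omega(\ell))\le\bar\Delta_j$. By \eqref{eq:lik} and the
constraint on the symbols, there is $c=c(\alpha,L)\ge1$ such that
\begin{equation}\label{eq:lik2}
\mathbf P(\omega(\ell)=\omega)\le m(\omega)\exp(c\,2^j-N_\omega)
\end{equation}
whenever the left side is positive. Since $m$ has mass at most $1$, the event
$N_{\omega(\ell)}>(c+1)2^j$ has probability at most $e^{-2}<1/4$. The event
$\Delta(\omega(\ell))>2\bar\Delta_j$ has probability at most $1/2$.

By \eqref{eq:lik2}, the possible values of $\omega(\ell)$ for which neither
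event occurs have $m$-mass at least $\frac14e^{-c2^j}$. With $B=c+4$,
\eqref{eq:near} now gives
\[
m\big\{\omega:\varrho_\delta(a_t,b_\omega)^2\le B2^j\big\}\ge e^{-B2^j}
\qquad\text{for all }\delta>4\bar\Delta_j .
\]
The measure $m$ does not depend on $t$. Together with \eqref{eq:l2}, this is
the hypothesis of Lemma~\ref{lem:bern} with $D=KA$. Hence
$\E(\max_t|\xi(t)|\mid\Pi)\le KA$ on an event of probability at least $0.98$.
By Markov's inequality, $\P(\osc\xi>KA)\le1/20$ for a larger $K$, and
Lemma~\ref{lem:basic} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
The upper bound is Proposition~\ref{prop:up} with $L=2$. For the lower bound,
suppose that $\P(\osc\xi>\lambda)\le1/20$. Subtracting $f_{t_0}$ does not change
$\Gamma_\alpha$, so we may assume \eqref{eq:Qstar}. Then
Proposition~\ref{prop:low} applies with $Q_0=Q_*$ and with $K\lambda$ in place
of $\lambda$. If $|w|=k-1$, then $\int Q_w\,d\mu\le k+2\le3k$. Hence $g_w$ and
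$F_w=(Q_w/3k)^{1/\alpha}$ form a scheme. With the signs of
Definition~\ref{def:scheme}, the sum in the proposition equals
$3^{-1/\alpha}\sum_{k\le n}r_k(t,\bx)$. Therefore
$\Gamma_\alpha(\cF)\le K\lambda$.

By Markov's inequality we may take any $\lambda>20^{1/\beta}\Lb{\osc\xi}$, which
gives the lower bound. If the paths are almost surely bounded, some finite
$\lambda$ works, so $\Gamma_\alpha(\cF)<\infty$. \qed

\subsection{Proof of Proposition~\ref{prop:env}}
The scheme keeps nonempty sets $V_0,V_1,\ldots\subset T$, all initially equal to
$T$. Let $d_j$ be the largest integer with $V_j\in\cV_{d_j}(\theta_j)$. Since
$\theta_j>b^{(2^j)}$, we have $d_j<2^j$. Using the functions $U$ and $L$ at scale
$\theta_j$, define the interval
\[
I_j(x)=\big[\min\big(L_{V_j,d_j}(x),U_{V_j,d_j}(x)\big),\ U_{V_j,d_j}(x)\big].
\]
By the maximality of $d_j$, its length satisfies $\|\,|I_j|\,\|_\alpha\le\theta_j$.
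By the definition of $U$ and $L$, the set of $t\in V_j$ with $f_t(x)$ above
$I_j(x)$ does not belong to $\cV_{d_j}(\theta_j)$. The same holds for the set of
$t\in V_j$ with $f_t(x)$ below $I_j(x)$. The set $V_0$ will never change, and
since $d_0=0$, the interval $I_0(x)$ contains every $f_t(x)$.

At step $k$, with $2^n\le k<2^{n+1}$, put
\[
F^\alpha=\frac14\sum_{j=0}^n2^{(j-n)/2}\Big(\frac{|I_j|}{\theta_j}\Big)^\alpha,
\]
so that $\|F\|_\alpha\le1$. Let $g(x)$ be the left endpoint of
$I_0(x)\cap\dots\cap I_l(x)$, where $l\le n$ is the largest index for which this
intersection is nonempty.

The symbol for $t$ at the point $x=x_k$ is chosen as follows. If $f_t(x)$ lies
in all of $I_0(x),\dots,I_n(x)$, the symbol is $1$ and nothing changes.
Otherwise let $j\ge1$ be the first index with $f_t(x)\notin I_j(x)$. The symbol
is $2(n-j)+2$ if $f_t(x)$ is above $I_j(x)$, and $2(n-j)+3$ if it is below. We
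then \emph{correct} $V_j$, keeping only the indices that lie on the same side as
$t$. The sets are thus measurable functions of the word. For a symbol that is
out of range, or that would make a set empty, we leave the sets unchanged.

Along the run for $t$, every $V_j$ contains $t$, and each correction of $V_j$
lowers $d_j$. So $V_j$ is corrected fewer than $2^j$ times, and
\[
s_1+\dots+s_k\le k+\sum_{j\le n}2^j\big(2(n-j)+3\big)\le11k .
\]
By the inequality of arithmetic and geometric means, $s_1\cdots s_k\le11^k$.

Let $i=i(k)\le n$ be the largest index with
$f_t(x_k)\in I_0(x_k)\cap\dots\cap I_i(x_k)$. Then $g(x_k)\in I_i(x_k)$ as well,
so
\[
r_k(t,\bx)\le2^{-n/\alpha}\,\frac{|I_i(x_k)|}{F(x_k)}
\le4^{1/\alpha}\,2^{-i/\alpha}\,\theta_i\,2^{-(n-i)/(2\alpha)} .
\]
A step with $i(k)=i$ either has $n=i$ or is a correction of $V_{i+1}$. There are
at most $3\cdot2^i$ such steps. Since $n-i\ge(J-i)_+$ when $k\ge2^J$, the result
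follows. \qed

\subsection{Proof of Theorem~\ref{thm:env}}
For the upper bound, assume that the series converges. Apply
Propositions~\ref{prop:env} and~\ref{prop:up} to the finite subsets of $T$, with
$J=0$ and $\theta_j=b^{(2^j)}(\cF)+\eta2^{-j}$. Then use \eqref{eq:dyadic} and
let $\eta\to0$.

For the lower bound, take any scheme and any set in $\cV_k(\theta)$. We choose
$x_1,\dots,x_k$ in turn, shrinking the set so that all its elements generate
the same word. Suppose the current set is $V\in\cV_{j+1}(\theta)$ and the current
word is $w$. Since $\|(U_{V,j}-L_{V,j})_+\|_\alpha>\theta\|F_w\|_\alpha$, there
is $x$ with $U_{V,j}(x)-L_{V,j}(x)>\theta F_w(x)$. Then
\[
U_{V,j}(x)-g_w(x)>\tfrac\theta2F_w(x)\qquad\text{or}\qquad
g_w(x)-L_{V,j}(x)>\tfrac\theta2F_w(x).
\]
Take $x$ as the next point. Replace $V$ by a subset $V'\in\cV_j(\theta)$ that
attains $U_{V,j}(x)$ in the first case, and $L_{V,j}(x)$ in the second. All
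$t\in V'$ give the same sign and satisfy $|f_t(x)-g_w(x)|/F_w(x)>\theta/2$.

After $k$ steps the set is still nonempty, so the cost is at least
$\theta H(k)/2$. Hence $\Gamma_\alpha(\cF)\ge H(k)b^{(k)}/2$, and
Theorem~\ref{thm:main} applies. \qed

\subsection{Proof of Corollary~\ref{cor:stat}}
The oscillation of the field with kernel $\cF_n$ lies between $M_n$ and $2M_n$,
and $b_n\le b^{(1)}\le2b_n$. This gives \eqref{eq:s1} and the lower bounds in
\eqref{eq:s2} and \eqref{eq:s3}.

Let $V\in\cV_{k+1}(\theta)$, and let $n_k$ be the least size of a member of
$\cV_k(\theta)$. If $U_{V,k}(x)>L_{V,k}(x)$, the subsets attaining these two
values are disjoint, so $|V|\ge2n_k$. On one of them,
$|f_t(x)|\ge(U_{V,k}(x)-L_{V,k}(x))/2$. Integrating $\sum_{t\in V}|f_t|^\alpha$,
we get $|V|b_1^\alpha\ge n_k(\theta/2)^\alpha$. By induction,
\[
b^{(k)}=0\quad\text{for }k>\log_2N,\qquad b^{(k)}\le2b_1N^{1/(\alpha k)} .
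\]
Since $k^{-1/\alpha}\le H(k)/k$, the first fact and Theorem~\ref{thm:env} give
\eqref{eq:s2}.

Put $R=2b_n/b_1\ge2$ and $\Lambda=\log N/\log R$. For $k\ge2\Lambda/\alpha$, the
second fact gives $b^{(k)}\le4b_nR^{-1/2}$. Since $H(uv)\le\lceil v\rceil H(u)$,
\[
\sum_kk^{-1/\alpha}b^{(k)}\le2b_nH(2\Lambda/\alpha)+4b_nR^{-1/2}H(\Lambda\log_2R)
\le Kb_nH(\Lambda).
\]
This proves \eqref{eq:s3}. \qed

\appendix
\section{Chaining for Bernoulli Sums}

The following lemma is a form of Talagrand's chaining with truncated distances
\cite{T93,T21}. We include a proof of the version that we use. Let $I$ be a
countable set, and define $\varrho_\delta$ on $\R^I$ as in
Section~\ref{sec:proofs}. It satisfies the triangle inequality and is
nonincreasing in $\delta$.

\begin{lemma}\label{lem:bern}
Let $T$ be finite, $B\ge1$ and $D>0$. Let $a_t\in\ell^2(I)$ satisfy
$\|a_t\|_2\le D$, and let $m$ be a countably supported measure on $\R^I$ of mass
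at most $1$. Suppose that for each $t$ there are numbers $\delta_j(t)\ge0$ with
$\sum_{j\ge1}2^j\delta_j(t)\le D$ and
\[
m\big\{b:\varrho_\delta(a_t,b)^2\le B2^j\big\}\ge e^{-B2^j}
\qquad\text{for all }j\ge1\text{ and }\delta>\delta_j(t).
\]
Then $\E\max_t|\sum_i\varepsilon_ia_t(i)|\le KBD$, with $K$ universal.
\end{lemma}

\begin{proof}
Put $d_0(t)=D$. For $j\ge1$ let $d_j(t)$ be the smallest of the numbers
$D2^{-l}$, $0\le l\le2j$, that exceeds $\delta_j(t)$. Then
$d_j\le2\delta_j+D4^{-j}$, so $\sum_{j\ge0}2^jd_j\le4D$. With
$e_j=d_j+d_{j-1}$ we have $\sum_{j\ge1}2^je_j\le12D$.

Fix $j\ge1$ and a possible value $d$ of $d_j$. Among the $a_t$ with $d_j(t)=d$,
choose a maximal family with mutual $\varrho_d$-distances greater than
$2\sqrt{B2^j}$. The balls of radius $\sqrt{B2^j}$ around its members are
disjoint, so there are at most $e^{B2^j}$ of them. We thus obtain vectors
$u_j(t)$ with
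\begin{equation}\label{eq:net}
\varrho_{d_j(t)}\big(a_t,u_j(t)\big)^2\le4B2^j,
\end{equation}
such that $(d_j(t),u_j(t))$ takes at most $(2j+1)e^{B2^j}\le e^{2B2^j}$ values.
Put $u_0(t)=0$. For one index $q\ge1$ with $e^{2^q}\ge|T|$, redefine
$u_q(t)=a_t$. Both properties hold for $0\le j\le q$.

Fix $t$ and drop it from the notation. Call $i$ \emph{bad at $j$} if
$|a(i)-u_j(i)|>d_j$. No coordinate is bad at $0$, and by \eqref{eq:net} at most
$4B2^j$ are bad at $j$. Let $J(i)$ be the first $j\in\{1,\dots,q\}$ with
$|u_j(i)-u_{j-1}(i)|>e_j$, and let $J(i)=\infty$ if there is none. Write
\[
a=\sum_{j=1}^qh_j+R,\qquad h_j=(u_j-u_{j-1})1_{\{J>j\}} .
\]
Then $R(i)=0$ if $J(i)=\infty$, and $R(i)=a(i)-u_{J(i)-1}(i)$ otherwise.

In the second case let $l<J(i)$ be the last index at which $i$ is not bad. If
$l=J(i)-1$, then $i$ is bad at $l+1$ and $|R(i)|\le d_l\le e_{l+1}$. If not,
then $i$ is bad at every $j$ with $l<j<J(i)$, and
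$|R(i)|\le d_l+\sum_{l<j<J(i)}e_j$. In both cases
$|R(i)|\le2\sum_je_j1\{i\text{ is bad at }j\}$. Therefore
\[
\|R\|_1\le8B\sum_j2^je_j\le96BD .
\]

Next, $\|h_j\|_2\le e_j\,\varrho_{e_j}(u_j,u_{j-1})\le4e_j\sqrt{B2^j}$. The vector
$h_j$ is determined by $(d_l,u_l)_{l\le j}$, so it takes at most $e^{4B2^j}$
values as $t$ varies. Let $y\ge4$. By Hoeffding's inequality, outside an event
of probability at most
\[
\sum_{j\ge1}2e^{4B2^j}e^{-y^2B2^j/2}\le4e^{-y^2/2},
\]
we have $|\sum_i\varepsilon_ih_j(i)|\le y\sqrt{B2^j}\,\|h_j\|_2\le4yB2^je_j$ for
all $j$ and $t$. Outside that event,
$\max_t|\sum_i\varepsilon_ia_t(i)|\le(48y+96)BD$. Integrating over $y$ completes
the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGZ} N. T. Andersen, E. Gin\'e and J. Zinn, The central limit theorem
for empirical processes under local conditions: the case of Radon infinitely
divisible limits without Gaussian component, \emph{Trans. Amer. Math. Soc.} 308
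(1988), 603--635.

\bibitem{AB} J.-Y. Audibert and O. Bousquet, Combining PAC-Bayesian and generic
chaining bounds, \emph{J. Mach. Learn. Res.} 8 (2007), 863--889.

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in
hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.

\bibitem{BM} W. Bednorz and R. Martynek, The suprema of infinitely divisible
processes, \emph{Ann. Probab.} 50 (2022), 397--417.

\bibitem{BMM} W. Bednorz, R. Martynek and R. Meller, The suprema of selector
processes with the application to positive infinitely divisible processes,
arXiv:2212.14636.

\bibitem{FW} S. Floyd and M. Warmuth, Sample compression, learnability, and the
Vapnik--Chervonenkis dimension, \emph{Machine Learning} 21 (1995), 269--304.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process},
Cambridge University Press, 2018.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces},
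Springer, 1991.

\bibitem{L} N. Littlestone, Learning quickly when irrelevant attributes abound:
a new linear-threshold algorithm, \emph{Machine Learning} 2 (1988), 285--318.

\bibitem{LZ} J. Liu and I. Zadik, A Bayesian proof of the Bernoulli theorem,
arXiv:2608.11031.

\bibitem{MP} M. B. Marcus and G. Pisier, Characterizations of almost surely
continuous $p$-stable random Fourier series and strongly stationary processes,
\emph{Acta Math.} 152 (1984), 245--301.

\bibitem{PRX} S. Panigrahi, P. Roy and Y. Xiao, Maximal moments and uniform
modulus of continuity for stable random fields, arXiv:1709.07135.

\bibitem{PP} J. Park and H. T. Pham, On a conjecture of Talagrand on selector
processes and a consequence on positive empirical processes, \emph{Ann. of
Math.} 199 (2024), 1293--1321.

\bibitem{RSS} A. Rakhlin, O. Shamir and K. Sridharan, Relax and randomize: from
value to algorithms, \emph{Adv. Neural Inf. Process. Syst.} 25 (2012).

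\bibitem{RST} A. Rakhlin, K. Sridharan and A. Tewari, Sequential complexities
and uniform martingale laws of large numbers, \emph{Probab. Theory Related
Fields} 161 (2015), 111--153.

\bibitem{S04} G. Samorodnitsky, Extreme value theory, ergodic theory and the
boundary between short memory and long memory for stationary stable processes,
\emph{Ann. Probab.} 32 (2004), 1438--1468.

\bibitem{ST} G. Samorodnitsky and M. S. Taqqu, \emph{Stable Non-Gaussian Random
Processes}, Chapman \& Hall, 1994.

\bibitem{SaT} D. Saxton and A. Thomason, Hypergraph containers, \emph{Invent.
Math.} 201 (2015), 925--992.

\bibitem{T87} M. Talagrand, Regularity of Gaussian processes, \emph{Acta Math.}
159 (1987), 99--149.

\bibitem{T88} M. Talagrand, Necessary conditions for sample boundedness of
$p$-stable processes, \emph{Ann. Probab.} 16 (1988), 1584--1595.

\bibitem{T93} M. Talagrand, Regularity of infinitely divisible processes,
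\emph{Ann. Probab.} 21 (1993), 362--432.

\bibitem{T21} M. Talagrand, \emph{Upper and Lower Bounds for Stochastic
Processes: Decomposition Theorems}, 2nd ed., Springer, 2021.

\bibitem{X} Y. Xiao, Uniform modulus of continuity of random fields,
\emph{Monatsh. Math.} 159 (2010), 163--184.

\end{thebibliography}
\end{document}
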